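\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\PP}{\mathcal P}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\VV}{\mathcal V}
\newcommand{\RR}{\mathcal R}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem*{thmprime}{Theorem 1$'$}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\title[Lagrangian fibrations and pairs-of-pants]
{Lagrangian fibrations and pairs-of-pants for complex algebraic varieties}
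\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mikhalkin showed that a smooth complex projective hypersurface admits a
singular torus fibration over a compactified tropical hypersurface, with one
Lagrangian fiber over each top-dimensional cell. We show that in every
dimension and degree the fibration can be chosen Lagrangian everywhere.
All its regular fibers are Lagrangian tori, all its singular fibers are
explicit isotropic polyhedra, and it still induces the decomposition into
pairs-of-pants. The fibers are the level sets of smooth Poisson commuting
functions.

The construction extends to complete intersections and to arbitrary
semistable projective degenerations. In the latter case the whole nearby
fiber acquires a Lagrangian torus fibration over a polyhedron that retracts
onto the dual complex.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main question}
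Let $V\subset\cp^{n+1}$ be a smooth hypersurface of degree $d$, with the
Fubini--Study form. The main theorem of \cite{M} provides a stratified
$T^n$-fibration $\lambda:V\to\bar\Pi$ over the compactification of any smooth
tropical hypersurface $\Pi$ of degree $d$. It cuts $V$ into $d^{n+1}$ copies
of the pair-of-pants $\PP_n$, the complement of $n+2$ generic hyperplanes in
$\cp^n$. The symplectic part of that theorem concerns finitely many
submanifolds: one fiber over each $n$-cell is Lagrangian, and a basis of
$H_n(\bar\Pi)$ lifts to Lagrangian spheres.

\begin{que}\label{q}
Can $\lambda$ be chosen so that the symplectic form vanishes on all its
fibers, including the singular ones?
\end{que}

The question makes sense for any degenerating family of projective
manifolds, with a dual complex in place of $\bar\Pi$.

\subsection{State of knowledge}

\subsubsection{Case $n=1$}
Any curve on a surface is Lagrangian, so the answer is yes.

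\subsubsection{Case $n=2$}
Evans and Mauri \cite{EM} constructed a Lagrangian torus fibration of the
open pair-of-pants $\PP_2$ over the tropical plane. They proposed it as a
local model for surfaces of general type. Their construction lifts a fibration
from the boundary divisor to its link. As they point out, this requires a
condition on curvature, which is automatic when the divisor is a curve.

\subsubsection{Case $d=n+2$}
For Calabi--Yau manifolds one usually looks for a fibration over a sphere.
See \cite{Zh} for topological fibrations of hypersurfaces, and \cite{Ru,CM}
for Lagrangian fibrations of threefolds.

\subsubsection{Arbitrary $n$ and $d$}
Ruddat and Zharkov \cite{RZ} mapped $\PP_n$ to the tropical hyperplane with
half-dimensional fibers, in the PL category. Lagrangian skeleta of affine
hypersurfaces, which are candidates for single fibers, were found in
\cite{N,Zhou,GS}, following \cite{RSTZ}. Morimura \cite{Mo} studied stratified
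fibrations of the Weinstein manifolds attached to fanifolds. For a normal
crossing degeneration, Fern\'andez de Bobadilla and Pe{\l}ka \cite{FP}
obtained a Lagrangian fibration on the part of the nearby fiber that lies over
the faces of dimensions $n$ and $n-1$ of the dual complex. We know of no
earlier answer to Question \ref{q} in general.

\subsection{Results of the paper}
The precise formulations are in section \ref{res}.

\subsubsection{Hypersurfaces}
Theorem \ref{main} answers Question \ref{q} positively for all $n$, $d$ and
$\Pi$. The other conclusions of \cite[Theorem 1]{M} are retained. The fiber
over a $k$-cell of $\Pi$ is $T^k\times K_{n-k}$, where $K_{n-k}$ is Nadler's
skeleton of $\PP_{n-k}$.

\subsubsection{Other varieties}
Theorem \ref{gen} removes the assumptions of codimension one and of
smoothness of $\Pi$. It also allows one to prescribe the singular fibers.
Theorem \ref{degen} treats every semistable projective degeneration, with no
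condition on the canonical class or on the monodromy.

\subsubsection{The method and its sources}
Let $\Phi^s$ be the Liouville flow of a suitably localized subvariety of
$(\C^*)^r$. Our local fibration is
$$p=\lim_{s\to\infty}e^{-s}\Log\circ\,\Phi^s .$$
The difference $p-\Log$ is bounded, and the differences arising from adjacent
cells of $\Pi$ agree. For a toric K\"ahler form adapted to $\Pi$, adding this
difference to the moment map produces the global fibration.

Localization is due to Mikhalkin \cite{M}. We use it in the form of monomial
cutoffs, as Abouzaid \cite{A} does. The idea of spreading fibers by the
Liouville flow, with the skeleton as the central fiber, is from \cite{EM}.
The product structure of the localized ends is also exploited in \cite{N,GS},
and convex potentials adapted to a polyhedron, in a different sense, appear in
\cite{Zhou}.

\section{Preliminaries}

\subsection{Polyhedral complexes and primitive pieces}\label{poly}
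Let $N=\R^r$ and let $M$ be its dual. We write points of $\T=(\C^*)^r$ as
$z=e^{x+i\theta}$ with $x\in N$. Fix a finite set $A$, vectors
$u_j\in\Z^r\subset M$ and numbers $h_j\in\R$, $j\in A$. Put
$$\ell_j(y)=\la u_j,y\ra-h_j,\qquad
\tau(y)=\{j\in A\mid \ell_j(y)=\max_k\ell_k(y)\}.$$
The level sets of $\tau$ are relatively open convex polyhedra in $N$, called
\emph{cells}. Let $\tau_F$ be the value of $\tau$ on a cell $F$. We write
$F\le G$ if $F$ lies in the closure of $G$, that is, if
$\tau_F\supset\tau_G$. A non-empty intersection $\tau_F\cap\tau_{F'}$ equals
$\tau_G$, where $G$ contains the midpoint of a segment from $F$ to $F'$.

For each cell choose $y_F\in F$. Let $N_F\subset N$ be the linear subspace
parallel to $F$, let $M_F\subset M$ be its annihilator, and let $N^F=N/N_F$.
The space $M_F$ is spanned by the $u_j-u_k$ with $j,k\in\tau_F$. Let $\T^F$ be
the quotient of $\T$ by the subtorus with Lie algebra $N_F\otimes\C$. We keep
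the notation $x\in N^F$ and $\theta$ for its coordinates. A cell $G\ge F$
defines a projection $\pi:\T^F\to\T^G$ and a relatively open cone
$\sigma_G\subset N^F$. The cone consists of those $x$ for which
$\la u_j,x\ra$, $j\in\tau_F$, is maximal exactly on $\tau_G$.

Suppose that $r=n+1$, that the $u_j$ are the lattice points of an
$r$-dimensional lattice polytope $\Delta$, and that the $\tau_F$ are the
simplices of a unimodular triangulation of $\Delta$. Then the union $\Pi$ of
the cells of dimension at most $n$ is a \emph{maximal dual $\Delta$-complex}
\cite{M}. Let $\Delta_d$ be the standard simplex dilated $d$ times. For
$\Delta_1$ and $h_j=0$ we get the tropical hyperplane $\Sigma_n$.

Such a complex is cut into pieces as follows. For bounded $F$ let $y_F$ be the
barycenter. For unbounded $F$ choose a vector $\xi_F$ in the relative interior
of its recession cone, depending only on that cone. To a chain
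$v=F_0<\dots<F_k\subset\Pi$ starting at a vertex associate the set of points
$$\sum_{F_i\text{ bounded}}a_iy_{F_i}+\sum_{F_i\text{ unbounded}}b_i\xi_{F_i},
\qquad a_i,b_i\ge0,\quad \sum a_i=1 .$$
These sets subdivide $\Pi$. The \emph{primitive piece} $U_v$ consists of the
points with $a_0>0$, over all chains starting at $v$. These are the pieces of
\cite{M}, with the cuts prolonged to infinity along the $\xi_F$. They are open
and disjoint, and their union is dense. For $j\notin\tau_v$ the function
$\max_k\ell_k-\ell_j$ has a positive lower bound on $U_v$. Indeed, it is
affine on the closure of $F_k$, positive at each $y_{F_i}$, and non-decreasing
along each $\xi_{F_i}$.

\subsection{Toric varieties and compactification}\label{toric}
Let $P=\{m\in M\mid d_i(m)\ge0\}$ be a Delzant polytope. Here
$d_i(m)=\la m,\nu_i\ra+\mathrm{const}$, and the $\nu_i$ are the primitive
inner normals of the facets. Let $\C T_P\supset\T$ be the corresponding smooth
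projective toric variety. Varying the real constants gives all its K\"ahler
classes. Put
$$n_{ij}=\la u_j,\nu_i\ra-\min_k\la u_k,\nu_i\ra,\qquad
A_i=\{j\mid n_{ij}=0\}.$$
We always assume that the normal fan of $P$ refines that of the convex hull of
the $u_j$. Thus the sets $A_i$ corresponding to the facets through any given
point of $P$ have a common element.

We use the following theorem of Guillemin and Abreu \cite{Ab,ACGT}. Suppose
that $\Psi-\frac12\sum d_i\log d_i$ is smooth on $P$, and that the restriction
of $\Psi$ to each open face of $P$, including $\Int P$, has positive definite
Hessian. Then the substitution $x=\nabla\Psi(m)$ turns
$\sum dm_k\wedge d\theta_k$ into a K\"ahler form on $\C T_P$ with moment map
$m$. Its class is determined by $P$.

The quotient of $\C T_P$ by the compact torus is a compactification of $N$
homeomorphic to $P$. The closure of $\Pi\subset N$ in it is denoted by
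$\bar\Pi$.

\subsection{Transversal families}
Let $\cp^A$ be the projective space with coordinates $w_j$, $j\in A$. The
monomials $w_j=e^{-Rh_j}z^{u_j}$ define a morphism $W_R:\C T_P\to\cp^A$. For a
cell $F$ define $W_F:\T^F\to\cp^A$ by $w_j=z^{u_j}$ for $j\in\tau_F$ and
$w_j=0$ otherwise. Its image is a $\T$-orbit. Let $O$ be the union of these
orbits.

\begin{lem}
The set $O$ consists of all limits of sequences $W_{R_\nu}(z_\nu)$ with
$R_\nu\to\infty$. In particular, it is compact.
\end{lem}
\begin{proof}
We have $W_R(ze^{Ry_F})\to W_F(z)$. Conversely, let $\sigma\subset A$ be the
support of a limit; we may assume $z_\nu\in\T$. Consider the linear functions
$\la u_j,x\ra-Rh_j-c$ of $(x,R,c)$. For suitable $c_\nu$ they are bounded
along the sequence for $j\in\sigma$, and tend to $-\infty$ for
$j\notin\sigma$. A bounded change of $(x_\nu,R_\nu,c_\nu)$ makes the former
vanish. After this change $\sigma=\tau(x_\nu/R_\nu)$ for large $\nu$. So
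$\sigma=\tau_F$ for some $F$. Finally, $W_F(\T^F)$ is closed among the points
with support $\tau_F$.
\end{proof}

\begin{defn}\label{tf}
Let $\ZZ\subset\cp^A$ be a smooth real submanifold of codimension $2(r-n)$,
closed in an open neighborhood of $O$ and transverse to every $W_F$. Suppose
that the sets
$$Y_F=W_F^{-1}(\ZZ)\subset\T^F,\qquad V_R=W_R^{-1}(\ZZ)\subset\C T_P
\quad(R\gg0)$$
are complex subvarieties. We call $V_R$ a \emph{transversal family}. Its
\emph{tropical limit} $\Pi$ is the union of the cells with $Y_F\neq\emptyset$.
For $F\subset\Pi$ we denote by $\Sigma_F\subset N^F$ the union of the cones
$\sigma_G$ with $F\le G\subset\Pi$.
\end{defn}

We shall see that $\Pi$ is closed and of pure dimension $n$, and that $V_R$ is
smooth for large $R$. We shall also see that each point of $\bar\Pi$ lies in
the closure of a unique smallest cell $F$. If the point lies on exactly $a$
facets at infinity, we say that it has \emph{type} $(F,a)$.

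\subsection{Liouville manifolds}
By a \emph{Liouville manifold} $(Y,\alpha)$ we mean the completion of a
compact Liouville domain. Its Liouville field $X$ is defined by
$\iota_Xd\alpha=\alpha$. Its \emph{skeleton} is the set of points whose
forward orbit is relatively compact. Two Liouville manifolds are
\emph{equivalent} if a diffeomorphism identifies their 1-forms up to the
differential of a compactly supported function. The members of a smooth family
of Liouville domains have equivalent completions \cite[Proposition 11.8]{CE}.

Fix a cell $F$ and a constant $\Lambda$. A \emph{$D$-cutoff} is a collection
$\chi$ of smooth functions $\chi_j:\T^F\to[0,1]$, $j\in\tau_F$, such that
$|d\chi_j|\le\Lambda$ in a fixed invariant metric, and $\chi_j=1$ wherever
$|w_j|\ge e^{-D}\max_k|w_k|$. Here $w=W_F(z)$. Put
$$Q(\chi)=\{z\in\T^F\mid[\chi_jw_j]\in\ZZ\}.$$
We view a Euclidean metric on $N^F$ as an isomorphism $q:N^F\to M_F$. For
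$c\in N^F$ put $\alpha_{q,c}=\la q(x-c),d\theta\ra$.

\begin{lem}\label{liou}
Let $q$ range over a compact convex set of metrics. There is $D_0$ such that
for all $D\ge D_0$, all $D$-cutoffs $\chi$ and all $q,c$, the set $Q(\chi)$ is
cut out transversally and $\alpha_{q,c}$ makes it a Liouville manifold. All
these Liouville manifolds are equivalent.
\end{lem}
\begin{proof}
Take a sequence of such data with $D_\nu\to\infty$, and points
$z_\nu\in Q(\chi^\nu)$. Passing to a subsequence, we may assume that the same
$w_k$ is the largest coordinate and that $W_F(z_\nu)\to w\in O$. In the affine
chart $w_k=1$ the maps $[\chi_jw_j]$ and $W_F$ differ at $z_\nu$ by
$O(e^{-D_\nu})$, together with their first derivatives. Hence $w\in\ZZ$, and
the differentials converge to the infinitesimal action of $\T^F$ at $w$. By
Definition \ref{tf} this linear map is transverse to $T_w\ZZ$, and the
preimage $E$ of $T_w\ZZ$ is a complex subspace. So for large $\nu$
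transversality holds at $z_\nu$, and the tangent spaces of $Q(\chi^\nu)$
converge to $E$. In particular they are symplectic.

Suppose in addition that $|x_\nu|/(1+|c_\nu|)\to\infty$ and
$x_\nu/|x_\nu|\to\xi$. For $j$ in the support of $w$ the numbers
$\la u_j-u_k,x_\nu\ra$ are bounded. Hence $\xi$ fixes $w$, and $\xi\in E$. The
Liouville field $X$ of $Q(\chi)$ is the symplectic orthogonal projection of
$(x-c)\partial_x$ to the tangent space. Thus $X(z_\nu)/|x_\nu|\to\xi$.

It follows that for large $D_0$ all the $Q(\chi)$ are closed symplectic
submanifolds, and $|X-x\partial_x|\le|x|/2$ wherever $|x|\ge D_0(1+|c|)$. So
$Q(\chi)$ is the completion of a large sublevel set of $|x|$. A segment in the
convex set of triples $(\chi,q,c)$ gives a smooth family of such domains.
\end{proof}

Taking $\chi_j=1$, we see that $Y_F$ is a Liouville manifold, well defined up
to equivalence.

\subsection{Lagrangian stratified fibrations}
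An \emph{isotropic set} in a symplectic manifold is a compact set that is a
finite disjoint union of isotropic submanifolds. Every $Y_F$ is equivalent to
a Liouville manifold whose skeleton is an isotropic set. To get one, perturb
the strictly plurisubharmonic function $|x|^2$ on a compact set to a Morse
function. The skeleton is then the union of the stable manifolds, and these
are isotropic \cite[Chapter 11]{CE}.

\begin{defn}
A continuous surjection from a closed symplectic $2n$-manifold to an
$n$-dimensional cell complex is a \emph{Lagrangian torus fibration} if every
fiber is an isotropic set, and over each open $n$-cell it is a smooth bundle
whose fibers are disjoint unions of Lagrangian tori (cf.\ \cite{EM}).
\end{defn}

Two maps to stratified spaces are \emph{isomorphic} if they are intertwined by
a diffeomorphism of the sources and a homeomorphism of the targets that is a
diffeomorphism on each stratum. For a maximal dual $\Delta$-complex, a point of
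type $(F,a)$ is called an \emph{$(l,k)$-point}, where $l=n-a$ and
$k=\dim F-a$. Following \cite{M}, a map to $\bar\Pi$ is a \emph{stratified
$T^n$-fibration} if it is a trivial $T^n$-bundle over each open $n$-cell, and
over a neighborhood of an $(l,k)$-point it is isomorphic to a model depending
only on $l$ and $k$.

\section{Statement of the results}\label{res}
Define the $n$-dimensional polyhedron
$$K_n=\Big\{(t,\theta)\in[0,1]^{n+1}\times T^{n+1}\ \Big|\ \sum t_j=1,\
\theta_j=0\text{ whenever }t_j>0\Big\}.$$

\begin{thm}\label{main}
Let $V\subset\cp^{n+1}$ be a smooth hypersurface of degree $d$, with the
Fubini--Study form, and let $\Pi$ be any maximal dual $\Delta_d$-complex. There
is a stratified $T^n$-fibration $\lambda:V\to\bar\Pi$ with the following
properties.
\begin{enumerate}
\item Every fiber over an open $n$-cell is a Lagrangian torus.
\item The fiber over an $(l,k)$-point is homeomorphic to $T^k\times K_{l-k}$,
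and is a finite union of isotropic submanifolds of dimension $l$. In
particular, all fibers over $\Pi$ are Lagrangian.
\item There is a topological embedding $\iota:\bar\Pi\to\R^{n+1}$, a smooth
immersion on each open cell, such that the components of $\iota\circ\lambda$
are Poisson commuting $C^\infty$ functions on $V$.
\item The preimage of each primitive piece is diffeomorphic to $\PP_n$.
\item There are $p_g=h^{n,0}(V)$ embedded Lagrangian spheres in $V$ whose
images form a basis of $H_n(\bar\Pi;\Z)$. The map
$\lambda^*:H^n(\bar\Pi;\Z)\to H^n(V;\Z)$ is injective.
\end{enumerate}
\end{thm}

\begin{thmprime}
Let $\Delta$ be an $(n+1)$-dimensional lattice polytope whose toric variety
has at most isolated singularities. Let $V$ be a generic hypersurface in it
with Newton polytope $\Delta$, and give $V$ the symplectic form induced by the
projective embedding associated with $\Delta$. Then the conclusions of Theorem
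\ref{main} hold for every maximal dual $\Delta$-complex.
\end{thmprime}

Both theorems rest on the following one.

\begin{thm}\label{gen}
Let $V_R\subset\C T_P$ be a transversal family with tropical limit $\Pi$, and
fix a K\"ahler class on $\C T_P$. For each cell $F\subset\Pi$ choose any
Liouville manifold $Y'_F$ equivalent to $Y_F$ whose skeleton $K_F$ is an
isotropic set. Then there are proper continuous maps $p_F:Y'_F\to\Sigma_F$
with $p_F^{-1}(0)=K_F$ such that the following holds for large $R$.

The manifold $V_R$, with any K\"ahler form in the restricted class, admits a
Lagrangian torus fibration $\lambda:V_R\to\bar\Pi$. Over a neighborhood of a
point of type $(F,a)$ it is isomorphic to the map
\begin{equation}\label{model}
\C^a\times(\R\times S^1)^{\dim F-a}\times Y'_F\longrightarrow
[0,\infty)^a\times\R^{\dim F-a}\times\Sigma_F
\end{equation}
over a neighborhood of the origin. This map is the product of the standard
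moment maps and $p_F$. Property $(3)$ of Theorem \ref{main} holds with
$\iota:\bar\Pi\to\R^r$.
\end{thm}

The last theorem does not involve a toric variety. Let $\VV$ be a complex
manifold of dimension $n+1$ with a proper holomorphic map $t$ to a disk.
Assume that it is \emph{semistable}: the central fiber $\VV_0=\sum E_i$ is a
reduced divisor with simple normal crossings. Let $H=\sum H_a$ be a divisor
such that $\VV_0+H$ is also reduced with simple normal crossings. Take a cell
$\Delta^{|I|-1}\times[0,\infty]^J$ for each connected component of
$\bigcap_{i\in I}E_i\cap\bigcap_{a\in J}H_a$, $I\ne\emptyset$, where
$\Delta^{|I|-1}$ is the simplex on $I$. Glue the cells according to the
inclusions of these components, and call the result $B(\VV,H)$. Shrinking the
factors $[0,\infty]$ deformation retracts it onto the dual complex of $\VV_0$.

\begin{thm}\label{degen}
Let $L$ be a relatively ample line bundle on a semistable degeneration $\VV$.
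After shrinking the disk, there is a divisor $H$ as above with the following
property. For $t\neq0$ the fiber $\VV_t$, with any K\"ahler form in the class
$c_1(L)$, admits a Lagrangian torus fibration $\VV_t\to B(\VV,H)$ with
connected fibers.
\end{thm}

\begin{rem}
By semistable reduction \cite{KKMS}, Theorem \ref{degen} applies after a base
change to any polarized algebraic family of smooth projective varieties over a
punctured curve. We make no claim about special Lagrangian fibers. For $d=n+2$
the base in Theorem \ref{main} is $\bar\Pi$, which is only homotopy equivalent
to a sphere.
\end{rem}

\section{Some examples}

\subsection{Riemann surfaces}
The polyhedron $K_0$ is a point, and $K_1$ consists of two circles joined by a
segment. So for $n=1$ the fiber over a trivalent vertex is the dumbbell spine
of a pair-of-pants. The fibers over the edges are circles, and these shrink to
points over the leaves of $\bar\Pi$.

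\subsection{Hypersurfaces and complete intersections}\label{ci}
Let $\ZZ$ be the hyperplane $\sum a_jw_j=0$. Then $V_R$ is given by Viro's
patchworking polynomial $\sum a_je^{-Rh_j}z^{u_j}$. By Bertini's theorem the
family is transversal for generic $a_j$, whatever the subdivision of the
Newton polytope. For a unimodular triangulation it is transversal for all
non-zero $a_j$, and $Y_F\cong\PP_{n-\dim F}$.

For several such polynomials, let $A$ be the product of their index sets, so
that $W_R$ maps to a Segre variety. Let $\ZZ$ be the preimage of the product of
the hyperplanes under a tubular retraction onto that variety. For generic
coefficients this is again a transversal family. Thus Theorem \ref{gen}
applies to complete intersections.

\subsection{The skeleton of a hyperplane}
The next statement is due to Nadler \cite{N}; see also \cite{Zhou}. We give a
short proof, since we need it for our equivalence class of Liouville forms.

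\begin{prop}\label{skel}
The pair-of-pants $\PP_n$ is equivalent to a Liouville manifold whose skeleton
is homeomorphic to $K_n$ and is a finite disjoint union of Lagrangian
submanifolds.
\end{prop}
\begin{proof}
Write $\PP_n=\{z_0+\dots+z_n=1\}$, and use the shifted coordinates
$x_j=\log|z_j|+D+2$. Choose a smooth non-decreasing function $\tilde\chi$ that
vanishes exactly on $(-\infty,0]$, is convex on $[0,1]$, and equals $1$ on
$[2,\infty)$. Put $\varphi(x)=\tilde\chi(x)e^{x-D-2}$. Then
$x\varphi'\ge\varphi\ge0$. Write $\varphi_j=\varphi(x_j)$ and
$f=\sum\varphi_je^{i\theta_j}$. By Lemma \ref{liou}, for large $D$ the
manifold $\{f=1\}$ with the form $\alpha=\sum x_jd\theta_j$ is equivalent to
$\PP_n$. Its Liouville field is
$$\dot x_j=x_j-\varphi_j\operatorname{Re}(\bar ce^{i\theta_j}),\quad
\dot\theta_j=\varphi_j'\operatorname{Im}(\bar ce^{i\theta_j}),\quad
c=\frac{\sum x_j\varphi_j'e^{i\theta_j}}{\sum\varphi_j\varphi_j'}.$$
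Indeed, this field annihilates $f$, and its contraction with $d\alpha$ is
$\alpha-\operatorname{Im}(\bar c\,df)$. The function $E=\sum\varphi_j-1$ is
non-negative, and
$$\dot E\ge\sum x_j\varphi_j'-\Big|\sum x_j\varphi_j'e^{i\theta_j}\Big|
\ge\sum x_j\varphi_j'-1-\sum(x_j\varphi_j'-\varphi_j)=E .$$
Also $\dot x_j=x_j$ when $x_j\le0$. So the skeleton lies in the compact set
$K$ where $E=0$ and all $x_j\ge0$.

On $K$ we have $\theta_j=0$ whenever $x_j>0$, and $t_j=\varphi_j$ identifies
$K$ with $K_n$. For a set of indices $I$, consider the locus where
$\theta_j=0$ for $j\in I$ and $x_j=0$ for $j\notin I$. There $c$ is real, so
the field is tangent to this locus. It is also tangent to each hypersurface
$x_j=0$. Hence $K$ is invariant, and it is the skeleton. The subsets of $K$
with a fixed set $\{j\mid x_j>0\}$ are Lagrangian submanifolds.
\end{proof}

\section{Localization and fibrations over fans}\label{fans}
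Fix a transversal family and manifolds $Y'_F$ as in Theorem \ref{gen}. Choose
Euclidean metrics $|\cdot|_F$ on the spaces $M_F$ such that the inclusions
$M_G\subset M_F$, $F\le G$, are isometric. For instance, restrict one metric
from $M$. Let $q_F:N^F\to M_F$ be the corresponding isomorphisms.

\subsection{The localized varieties}
Choose a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on
$[1,\infty)$. For $0\le s\le1$ define a smooth map $\kappa^s:\cp^A\to\cp^A$ by
$$\kappa^s(w)=[(1-s+s\chi_j)w_j],\qquad
\chi_j=\prod_k\chi(\log|w_k/w_j|-D).$$
On each $\T^F$ the functions $1-s+s\chi_j$ form a $D$-cutoff, with $\Lambda$
independent of $D$. Fix $D$ large enough for Lemma \ref{liou} and for Lemma
\ref{isot} below. Then
$$Q_F=(\kappa^1W_F)^{-1}(\ZZ),\qquad\alpha^0_F=\la q_Fx,d\theta\ra$$
is a Liouville manifold equivalent to $Y_F$.

Put $\tau^C(w)=\{j\mid|w_j|\ge e^{-C}\max_k|w_k|\}$. For $G>F$ let
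$\RR_G(C)\subset\T^F$ be the open set where $\tau^C(W_F(z))\subset\tau_G$. It
is given by $\gap_G(x)>C$, where
$$\gap_G(x)=\max_{k\in\tau_G}\la u_k,x\ra-
\max_{j\in\tau_F\smallsetminus\tau_G}\la u_j,x\ra .$$
This function is Lipschitz, positively homogeneous and positive on $\sigma_G$.
Hence the sets $\RR_G(C)$, $G>F$, cover the complement of a compact subset of
$\T^F$. The coordinates outside $\tau^{D+1}(w)$ have no effect on
$\kappa^1(w)$. Therefore
\begin{equation}\label{prod}
Q_F=\pi^{-1}(Q_G)\quad\text{in }\RR_G(C),\qquad C\ge D+1 .
\end{equation}
It follows that $\Pi$ is closed. If $F\subset\Pi$ and $\dim F<n$, then $Q_F$ is
not compact, so it meets some $\RR_G(C)$. Thus $\Pi$ has pure dimension $n$.

\begin{defn}
A collection of continuous functions $f_F$ on the $Q_F$, with values in $\R$
or in $M$, is \emph{coherent} if there is $C\ge D+1$ such that
$f_F=f_G\circ\pi$ on $Q_F\cap\RR_G(C)$ for all $F<G$.
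\end{defn}

Coherent functions are bounded, by downward induction on $\dim F$.

Let $H_F$ be smooth coherent real functions, and put
$\alpha_F=\alpha_F^0+dH_F$. Denote the Liouville field of $\alpha_F$ by $X_F$,
and derivatives along it by a dot. Put
$$b_F=q_F(\dot x-x):Q_F\to M_F .$$

\begin{lem}\label{drift}
The functions $b_F$ are coherent, and hence bounded.
\end{lem}
\begin{proof}
For $G>F$ we have the orthogonal splitting
$N^F=(N_G/N_F)\oplus q_F^{-1}(M_G)$. The second summand is identified with
$N^G$, and $q_F$ restricts to $q_G$ on it. Let $x'$ and $d\theta'$ denote
components in the first summand. By \eqref{prod}, in $\RR_G(C)$ the manifold
$Q_F$ is locally a product, with
\begin{equation}\label{split}
\alpha_F=\la q_Fx',d\theta'\ra+\pi^*\alpha_G .
\end{equation}
Thus $X_F=x'\partial_{x'}+X_G$ there.
\end{proof}

In particular $(Q_F,\alpha_F)$ is the completion of a large sublevel set of
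$|x|$.

\begin{lem}\label{choose}
The coherent functions $H_F$ can be chosen so that each $(Q_F,\alpha_F)$ is
identified with $Y'_F$ by a diffeomorphism preserving the 1-forms.
\end{lem}
\begin{proof}
Suppose that the $H_G$ are defined for all $G>F$ and are coherent with constant
$C$. The functions $H_G\circ\pi$ on $Q_F\cap\RR_G(C)$ agree on overlaps.
Indeed, a non-empty intersection $\RR_G(C)\cap\RR_{G'}(C)$ equals
$\RR_{G''}(C)$, where $\tau_{G''}=\tau_G\cap\tau_{G'}$, and there both
functions are pulled back from $H_{G''}$. So there is a smooth function $H'$
on $Q_F$ that agrees with all of them outside a compact set. It is coherent
with the $H_G$ for a larger $C$.

Lemma \ref{drift} applies to $sH'$ and the $sH_G$, uniformly for $s\in[0,1]$.
Hence $(Q_F,\alpha_F^0+dH')$ is equivalent to $(Q_F,\alpha_F^0)$, and so to
$Y'_F$. By the definition of equivalence, we obtain $H_F$ by adding a
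compactly supported function to $H'$. This preserves coherence, after a
further increase of $C$.
\end{proof}

From now on we fix such $H_F$ and identify $Q_F$ with $Y'_F$.

\subsection{The limit of the Liouville flow}
Let $\Phi^s$ be the flow of $X_F$. We have
\begin{equation}\label{integral}
e^{-s}x(\Phi^sz)=x(z)+q_F^{-1}\int_0^se^{-u}\,b_F(\Phi^uz)\,du .
\end{equation}
By Lemma \ref{drift} this converges uniformly as $s\to\infty$. Denote the
limit by $p_F(z)$, and put
$$\eta_F=q_F(p_F-x):Q_F\to M_F .$$

\begin{prop}\label{local}
\begin{enumerate}
\item The functions $\eta_F$ are coherent.
\item The map $p_F$ is a proper continuous surjection onto $\Sigma_F$, and
$p_F^{-1}(0)=K_F$.
\item Let $y\in\sigma_G\subset\Sigma_F$ and $k=\dim G-\dim F$. Over a
neighborhood of $y$ the map $p_F$ is isomorphic to
$(\R\times S^1)^k\times Q_G\to\R^k\times\Sigma_G$ over a neighborhood of the
origin. The orthogonal projection of $p_F$ to $N_G/N_F$ is smooth there.
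\item All fibers of $p_F$ are isotropic sets.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{integral}, the point $e^{-s}x(\Phi^sz)$ stays within a fixed
distance of $x(z)$ for $s\ge0$. So there is a constant $C_1$ with
$$\gap_G(x(\Phi^sz))\ge e^s(\gap_G(x(z))-C_1).$$
Thus a forward orbit starting in $\RR_G(C+C_1)$ stays in $\RR_G(C)$, and
projects to an orbit of $X_G$. Now (1) follows from \eqref{integral} and Lemma
\ref{drift}.

The map $p_F$ is continuous. It is proper because $p_F-x$ is bounded. It
satisfies $p_F\circ\Phi^s=e^sp_F$. Hence $p_F(z)=0$ exactly when the forward
orbit of $z$ is bounded, that is, when $z\in K_F$.

Let $y\in\sigma_G$ for any cell $G>F$. Using the flow, we may replace $y$ by
$e^sy$, and so assume that $\gap_G(y)$ is as large as we like. Then over the
unit ball about $y$ the map $p_F$ coincides, by (1) and \eqref{prod}, with
$$(x',\,p_G\circ\pi):\pi^{-1}(Q_G)\to(N_G/N_F)\oplus N^G .$$
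The projection $\pi$ splits, so $\pi^{-1}(Q_G)\cong(\R\times S^1)^k\times Q_G$
with $x'$ as the coordinate in $\R^k$. This proves (3). The fiber over $y$ is
$T^k\times K_G$, which is non-empty exactly when $G\subset\Pi$. This proves
(2). By \eqref{split}, we have $d\alpha_F=\pi^*d\alpha_G$ on a level set of
$x'$, so the fiber is an isotropic set. The flow only rescales $d\alpha_F$,
and (4) follows.
\end{proof}

\section{Proof of the main theorems}
We keep the notation of section \ref{fans}, and take $P$ to represent the
given K\"ahler class.

\subsection{An adapted K\"ahler form}

\begin{lem}\label{pot}
There is a smooth function $\psi:M\to\R$ with uniformly positive definite
Hessian such that
\begin{enumerate}
\item[(a)] $\tau(\nabla\psi(m))\subset A_i$ for $m$ in the $i$-th facet of $P$;
\item[(b)] if $m\in P$ and $\nabla\psi(m)\in F$, then
$\Hess\psi|_{M_F}=|\cdot|_F^2$ in a neighborhood of $m$.
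\end{enumerate}
\end{lem}
\begin{proof}
Start with $\psi=\sum\gamma(d_i)$. Here $\gamma''$ has a positive lower bound
on $\R$, and $\gamma'(u)=\log(u+\epsilon)$ on the intervals $d_i(P)$. Up to a
common factor, $e^{\ell_j(\nabla\psi)}$ equals
$e^{-h_j}\prod_i(d_i+\epsilon)^{n_{ij}}$ on $P$. At $\epsilon=0$ these
functions have no common zero, and those with $j\notin A_i$ vanish on the
$i$-th facet. So (a) holds for small $\epsilon$. It survives $C^1$-small
changes of $\psi$.

We arrange (b) one cell at a time, in order of increasing dimension. Note that
$\nabla\psi:M\to N$ is a diffeomorphism. Let $F$ be the next cell, and let
$S=(\nabla\psi)^{-1}(y_F+N_F)$. By convexity, $S$ meets each translate of
$M_F$ once and transversally. So we can write $m=\bar m+\zeta$ with
$\bar m\in S$ and $\zeta\in M_F$. Put
$$\psi^F(m)=\psi(\bar m)+\la\zeta,y_F\ra+\tfrac12|\zeta|_F^2,\qquad
\Theta=\psi^F-\psi .$$
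Then $\Theta$ and $d\Theta$ vanish on $S$. At points of $S$ the spaces $TS$
and $M_F$ are orthogonal for $\Hess\psi$, and $\Hess\Theta$ has $TS$ in its
kernel. Hence $\Hess\psi^F$ is positive definite along $S$.

By induction and the compatibility of the metrics, $\Theta$ vanishes
identically near every point of $P$ that is mapped to a proper face of $F$. So
the set of points of $P\cap(\nabla\psi)^{-1}(F)$ near which
$\Theta\not\equiv0$ is compact. Choose a function $\phi:S\to[0,1]$, compactly
supported in $(\nabla\psi)^{-1}(F)$ and equal to $1$ near this set. Choose
also $\chi_\epsilon:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and supported
in $[0,\epsilon]$, with $|u\chi_\epsilon'(u)|\le\epsilon$ and
$|u^2\chi_\epsilon''(u)|\le\epsilon$. A slowly varying function of $\log u$
will do. Replace $\psi$ by
$$\psi+\phi(\bar m)\chi_\epsilon(|\zeta|_F)\,\Theta .$$
Since $\Theta=O(|\zeta|^2)$ and $d\Theta=O(|\zeta|)$, the change is
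$C^1$-small. For the same reason, the new Hessian is a convex combination of
$\Hess\psi$ and $\Hess\psi^F$ up to $O(\epsilon)$. So it is positive definite
for small $\epsilon$.

The gradient is unchanged on $S$. The function is unchanged near the preimages
of the cells treated earlier. As the gradient is still bijective, the
preimages of $F$ and of these cells are the same as before. Thus (b) now holds
for all of them.
\end{proof}

Fix $\delta>0$ such that the inclusion in (a) holds whenever $m\in P$ and
$d_i(m)\le\delta$. Let $\rho$ be a non-decreasing function on $[0,\infty)$,
smooth and positive on $(0,\infty)$, with $\rho(u)=\sqrt u$ near $0$ and
$\rho=1$ on $[\delta,\infty)$. Let $g$ be a primitive of $\log\rho$. By
\ref{toric}, the function
$$\Psi=R\psi+\sum g(d_i)$$
defines a K\"ahler form $\omega_R$ in the given class. Denote its moment map
by $\mu$. At a point with $\mu=m$ we have, up to a common factor,
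\begin{equation}\label{mon}
|w_j|=e^{R\ell_j(\nabla\psi(m))}\prod_i\rho(d_i(m))^{n_{ij}} .
\end{equation}

Put $\hat F=P\cap(\nabla\psi)^{-1}(F)$ and
$\hat\Pi=P\cap(\nabla\psi)^{-1}(\Pi)$. By \eqref{mon} and the choice of
$\delta$, the points $\nabla\psi(m)$ and $R^{-1}\nabla\Psi(m)$ lie in the same
cell. So $R^{-1}\nabla\Psi$ identifies $\hat\Pi\cap\Int P$ with $\Pi$.

Call a closed ball $B$ centered in $P$ an \emph{$F$-chart} if for all
$m\in B\cap P$:
\begin{itemize}
\item $\tau(\nabla\psi(m))\subset\tau_F$;
\item $\Hess\psi|_{M_F}=|\cdot|^2_F$ near $m$;
\item $\tau_F\subset A_i$, and hence $\nu_i\in N_F$, whenever
$d_i(m)\le\delta$.
\end{itemize}
A small ball about a point of $\hat F$ is an $F$-chart. Fix finitely many
charts whose concentric half-balls cover $P$. There is $c>0$ such that on each
of these $F$-charts
\begin{equation}\label{small}
\ell_j(\nabla\psi)\le\max_k\ell_k(\nabla\psi)-c\qquad(j\notin\tau_F).
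\end{equation}
The function $\psi$, the charts and $c$ do not depend on $D$ or $R$.

On an $F$-chart put $\xi(m)=\nabla\psi(m)-y_F\bmod N_F$. Adding $\zeta\in M_F$
to $m$ adds $q_F^{-1}\zeta$ to $\xi$. So $(m|_{N_F},\xi)$ are coordinates on
$B\cap P$. The facets meeting $B$ are given by equations in $m|_{N_F}$, and
$\hat\Pi$ is given by $\xi\in\Sigma_F$. In particular $\hat\Pi$ is the closure
of $\hat\Pi\cap\Int P$. We identify it with $\bar\Pi$. The points of type
$(F,a)$ are then the points of $\hat F$ lying on exactly $a$ facets.

Let $\pi_F(z)\in\T^F$ be the image of $ze^{-Ry_F}$. Over an $F$-chart this map
extends holomorphically to the toric boundary, since the relevant $\nu_i$ lie
in $N_F$. The coordinates of $W_R(z)$ indexed by $\tau_F$ are proportional to
those of $W_F(\pi_Fz)$, and
\begin{equation}\label{xi}
x(\pi_Fz)=R\,\xi(\mu(z)).
\end{equation}

\subsection{Localization of $V_R$}
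Put $Q^s=(\kappa^sW_R)^{-1}(\ZZ)\subset\C T_P$, so that $Q^0=V_R$.

\begin{lem}\label{isot}
If $D$ is large and $R\ge D^2$, then the $Q^s$, $0\le s\le1$, form a smooth
family of closed $\omega_R$-symplectic submanifolds.
\end{lem}
\begin{proof}
Work over an $F$-chart, with the K\"ahler metric of $R\omega_R$. For $u\in M$
the forms $\la u,dx\ra$ and $\la u,d\theta\ra$ have squared norm
$$R^{-1}\Hess\Psi(u,u)=\Hess\psi(u,u)+R^{-1}\sum g''(d_i)\la u,\nu_i\ra^2 .$$
For $u\in M_F$ this equals $|u|_F^2$. So $\pi_F$ is a holomorphic Riemannian
submersion to the flat torus $(\T^F,q_F)$.

Let $w_k$ be the largest coordinate, and let $j\notin\tau_F$. By \eqref{mon}
and \eqref{small},
$$|w_j/w_k|\le e^{-cR}\prod_i\rho(d_i)^{n_{ij}},\qquad
|d\log(w_j/w_k)|^2=O\Big(1+\sum_in_{ij}^2g''(d_i)\Big).$$
The function $\rho^2g''=\rho\rho'$ is bounded. Hence $w_j/w_k$ and its
differential are $O(e^{-cR})$. By continuity this also holds on the toric
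boundary. Since $cR>D+1$, these coordinates have $\chi_j=0$ and do not affect
the other cutoffs. So $\kappa^sW_R$ and $\kappa^sW_F\pi_F$ differ by
$O(e^{-cR})$, together with their first derivatives.

Now take a sequence of points of the $Q^s$ with $D\to\infty$, as in Lemma
\ref{liou}, and use unitary frames. Along a subsequence, the differential of
$\kappa^sW_R$ converges to a complex orthogonal projection followed by the
infinitesimal action of $\T^F$ at a point of $O\cap\ZZ$. This map is
transverse to $T\ZZ$, and the preimage of $T\ZZ$ is complex. So for large $D$
transversality holds everywhere and all the tangent spaces are symplectic.
\end{proof}

By Moser's theorem, $Q=Q^1$ is symplectomorphic to $(V_R,\omega_R)$, and hence
to $V_R$ with any cohomologous K\"ahler form. We construct the fibration on
$Q$. From now on $D$ and all the data of section \ref{fans} are fixed, and $R$
is large.

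\subsection{Proof of Theorem \ref{gen}}
Let $C$ be a constant of coherence for the $\eta_F$, and let $cR>C$. Over an
$F$-chart we have $\tau^C(W_R(z))\subset\tau_F$, so $Q=\pi_F^{-1}(Q_F)$ there.
Over the overlap of an $F$-chart and an $F'$-chart we have
$\tau^C(W_R(z))\subset\tau_F\cap\tau_{F'}=\tau_G$. Hence
$\eta_F\pi_F=\eta_G\pi_G=\eta_{F'}\pi_{F'}$ there. These functions therefore
glue to a continuous function $\eta:Q\to M$, bounded independently of $R$.
Define
\begin{equation}\label{lambda}
\lambda=\mu+R^{-1}\eta .
\end{equation}

Consider an $F$-chart $B$, away from an $O(1/R)$-neighborhood of $\partial B$.
There $\eta\in M_F$, so $\lambda(z)$ lies in $P$, on the same facets as
$\mu(z)$. By \eqref{xi}, in the coordinates of the chart,
\begin{equation}\label{chart}
\lambda=\big(\mu|_{N_F},\ R^{-1}p_F\circ\pi_F\big).
\end{equation}
In particular $\lambda$ takes values in $\hat\Pi$.

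Split the compact torus as the product of the subtorus with Lie algebra $N_F$
and a complement. All facets meeting $B$ have their normals in $N_F$. So
$\mu^{-1}(\Int B)$ is an open subset of a product $Y\times\T^F$, where $Y$ is a
toric manifold of dimension $2\dim F$ with moment map $\mu|_{N_F}$, and the
second projection is $\pi_F$. This subset is specified by the condition that
$(\mu|_{N_F},R^{-1}x)$ be the coordinates of a point of $\Int B$. In it $Q$
coincides with $Y\times Q_F$. Since $p_F-x$ is bounded, near any point of the
half-ball the map $\lambda$ is the full product of the moment map of $Y$ and
$R^{-1}p_F$. Proposition \ref{local} now shows that $\lambda$ is onto
$\hat\Pi$ and has the local models \eqref{model}.

On a level set of $\mu|_{N_F}$, formula \eqref{xi} gives
$d\mu=R^{-1}q_F\,\pi_F^*dx$. So $\omega_R$ restricts there to
$R^{-1}\pi_F^*d\alpha_F$. By Proposition \ref{local}(4), all fibers of
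$\lambda$ are isotropic sets. If $\dim F=n$, then $Q_F$ is finite, so over $F$
the map $\lambda$ is a smooth bundle of finite unions of Lagrangian tori. Thus
$\lambda$ is a Lagrangian torus fibration.

It remains to construct $\iota$. We use an elementary fact.

\begin{lem}\label{flat}
Let $\zeta$ be a continuous vector-valued function on a manifold, smooth where
it is non-zero. Let $K$ be a compact set and let $\epsilon>0$. There is a
smooth non-decreasing function $f$, positive on $(0,\infty)$ and equal to $1$
on $[\epsilon,\infty)$, such that $f(|\zeta|)\zeta$ is smooth near $K$.
\end{lem}
\begin{proof}
Take smooth non-decreasing functions $f_\nu$ that vanish near $0$ and equal
$1$ on $[\epsilon/\nu,\infty)$. Each $f_\nu(|\zeta|)\zeta$ is smooth. Put
$f=\sum c_\nu f_\nu$, where the $c_\nu>0$ have sum $1$. If they decrease fast
enough, then this series and $\sum c_\nu f_\nu(|\zeta|)\zeta$ converge with
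all derivatives, the latter on a compact neighborhood of $K$.
\end{proof}

Let $G\subset\Pi$. A point of $P$ near $\hat G$ is uniquely of the form
$\bar m+\zeta$ with $\bar m\in\hat G$ and $\zeta\in M_G$. Here $\bar m$ is a
smooth function of $m|_{N_G}$, and $\hat\Pi$ is given by
$\zeta\in q_G\Sigma_G$. By \eqref{lambda} and Proposition \ref{local}(3),
\begin{equation}\label{tang}
\lambda|_{N_G}\text{ is smooth near }\lambda^{-1}(\hat G)
\text{ for every }G\subset\Pi.
\end{equation}
In particular, $\lambda$ is smooth over $\hat G$ if $\dim G=n$.

Suppose that, after composition with a cell-preserving homeomorphism of
$\hat\Pi$, the map $\lambda$ satisfies \eqref{tang} and is smooth over all
$\hat G$ with $\dim G>k$. For the $k$-cells $G$ choose disjoint thin tubes
$|\zeta|\le\epsilon(\bar m)$, which meet only the cells $\ge G$. Let
$\epsilon$ be positive and continuous on $\hat G$, and tend to $0$ at the
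proper faces of $G$. Over such a tube $\bar m\circ\lambda$ is smooth, and
$\zeta\circ\lambda$ is smooth where it is non-zero. Apply Lemma \ref{flat},
and glue by a locally finite partition of unity on $\hat G$. We get a function
$f(\bar m,|\zeta|)$, equal to $1$ near the boundary of the tube, such that
$$\bar m+\zeta\longmapsto\bar m+f(\bar m,|\zeta|)\,\zeta$$
has smooth composition with $\lambda$ over the tube. Extended by the identity,
these maps give a homeomorphism of $\hat\Pi$ that is a diffeomorphism on each
stratum. Near $\hat F$ with $\dim F<k$ it moves points only along spaces
$M_G\subset M_F$. So \eqref{tang} is preserved.

Downward induction on $k$ gives $\iota$ such that $\iota\circ\lambda$ is
smooth. Over the open $n$-cells its components are constant on the leaves of a
Lagrangian foliation, so they commute there. By \eqref{model} the complement
of this region is a finite union of submanifolds of dimension less than $2n$.
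So they commute everywhere. This proves Theorem \ref{gen}.

\subsection{Proof of Theorems \ref{main} and 1$'$}
It suffices to prove Theorem 1$'$. Choose a projective toric resolution
$\C T_P$ that is an isomorphism over the smooth locus. The singular points
correspond to vertices of $\Delta$, which $V$ and $\bar\Pi$ avoid. So neither
$V$ nor $\bar\Pi$ changes. The pull-back of the given class, minus a suitable
small exceptional divisor, is a K\"ahler class with the same restriction to
$V$. Take $\ZZ=\{\sum w_j=0\}$. By Moser's theorem we may replace $V$ by
$V_R$.

\subsubsection*{The local models}
Choose $|\cdot|_F$ so that the simplex $\tau_F$ is regular with unit edges.
These metrics are compatible. Take the $Y'_F$ from Proposition \ref{skel}, and
order the set $A$. By unimodularity, $W_F$ identifies $\T^F$ with the torus of
a projective space with ordered coordinates. Under this identification $q_F$
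and $Q_F$ depend only on $\dim F$. The projection $\T^F\to\T^G$ depends only
on the position of $\tau_G$ in $\tau_F$. So the step in Lemma \ref{choose} can
be made once for each dimension. Then $p_F$ is one and the same map
$\PP_{n-\dim F}\to\Sigma_{n-\dim F}$ for all cells of a given dimension, and
\eqref{model} depends only on $(l,k)$. Theorem \ref{gen} thus gives a
stratified $T^n$-fibration with properties (1)--(3).

\subsubsection*{The pairs-of-pants}
On $\lambda^{-1}(\Pi)=Q\cap\T$ put $y=x/R$ and
$\lambda^\circ=R^{-1}\nabla\Psi\circ\lambda\in\Pi$. The terms involving $g$
take the same values at $\mu$ and at $\lambda$. Therefore
\begin{equation}\label{diff}
\lambda^\circ-y=\nabla\psi(\mu+\eta/R)-\nabla\psi(\mu)=O(1/R).
\end{equation}
Let $v$ be a vertex. By the end of \ref{poly}, there is a neighborhood of
$U_v$ in $N$, of uniform width, in which $\Pi=v+\Sigma_v$ and over which $Q$
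is a translate of $Q_v$, with $\eta=\eta_v$. Differentiate there along $X_v$.
We have $\dot y=y-v+O(1/R)$, and $\dot\eta=\eta-b_v$ is bounded.

We claim that $\dot\mu$ is bounded as well. Put $\mathsf H=R^{-1}\Hess\Psi$.
Then
$$\mathsf H\dot\mu=\dot y=R^{-1}\sum g'(d_i)\nu_i+O(1).$$
Pair this with $\dot\mu$ and use $|g'|=O(1+\sqrt{g''})$. We get
$\mathsf H(\dot\mu,\dot\mu)=O(\mathsf H(\dot\mu,\dot\mu)^{1/2})$. Since
$\mathsf H\ge\Hess\psi$, the claim follows. Differentiating \eqref{diff} now
gives
$$\dot\lambda^\circ=\lambda^\circ-v+O(1/R).$$

The piece $U_v$ is given in $v+\Sigma_v$ by $\beta(y-v)<1$, where
$\beta=1-a_0$ extends to a positively homogeneous Lipschitz function on $N$.
So for large $R$ a trajectory can cross the level
$\beta(\lambda^\circ-v)=1$ only upwards. Thus $U=\lambda^{-1}(U_v)$ is an open
subset of $Q_v$ that contains $K_v$ and is invariant under the backward flow.

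Let $\Gamma\subset U$ be a compact hypersurface that meets each orbit in
$Q_v\smallsetminus K_v$ once and transversally. Multiply $X_v|_U$ by a positive
function, equal to $1$ near the domain bounded by $\Gamma$, so that it becomes
complete on $U$. Matching the two flows outside this domain gives a
diffeomorphism $U\cong Q_v\cong\PP_n$. This proves (4).

\subsubsection*{The spheres}
Here we adapt the patchworking argument of \cite{M}. We recall from there that
$\bar\Pi$ is homotopy equivalent to a wedge of $p_g$ spheres $S^n$, and that
$p_g$ is the number of interior lattice points $u_j$ of $\Delta$. For each such
$j$ choose $m_j\in\Int P$ with $\tau(\nabla\psi(m_j))=\{j\}$.

The function $\sum_{k\ne j}|w_k/w_j|$ of $x$ is convex and proper. For large
$R$ it is less than $1$ over $m_j$, and greater than $1$ over the other $m_k$.
Its level set at height $1$, placed in $\{\theta=0\}$, is therefore a
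Lagrangian sphere in the hypersurface $\sum_{k\ne j}w_k=w_j$. This hypersurface
is smooth by \ref{ci} and Lemma \ref{isot}. The image of the sphere under $\mu$
has winding number $\delta_{jk}$ about $m_k$.

Join this hypersurface to $V_R$ through smooth hypersurfaces $\sum a_kw_k=0$
with $\frac12<|a_k|<2$. This is possible because the singular ones form a
proper analytic subset. Then continue through the $Q^s$. No member of this
family meets $\mu^{-1}(m_k)$, where one monomial dominates. Moser's isotopy
carries the sphere to a Lagrangian sphere in $Q$ with the same winding
numbers. Since $\lambda-\mu=O(1/R)$, its image under $\lambda$ has these
winding numbers too. So the $p_g$ images form a basis of
$H_n(\bar\Pi;\Z)\cong\Z^{p_g}$. Evaluation on the spheres shows that
$\lambda^*$ is injective. This proves (5).

\subsection{Proof of Theorem \ref{degen}}
We present the fibers as a transversal family. The use of many general
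sections for this purpose follows Luxton and Qu \cite{LQ}.

Let $E_1,\dots,E_b$ be the components of $\VV_0$, and let $\sigma_i$ be the
canonical section of $\mathcal O(E_i)$. Trivialize $\mathcal O(\VV_0)$ so that
$\prod\sigma_i=t$. Put $E_0=0$ and $\sigma_0=1$. Replacing $L$ by a power and
shrinking the disk, we may assume that all $L(-E_i)$, $0\le i\le b$, are
relatively very ample. For each $i$ choose finitely many general sections
$s_a$, $a\in B_i$, of $L(-E_i)$ that define a relative embedding. Let $H_a$ be
their divisors. By Bertini's theorem on the strata of $\VV_0$, the divisor
$\VV_0+\sum H_a$ has simple normal crossings near $\VV_0$.

The sections $Z_a=\sigma_is_a$, $a\in B_i$, of $L$ embed $\VV_t$ in a
projective space $\cp^r$, which we take for $\C T_P$. Let $A$ consist of all
monomials of degree $b$ in the $Z_a$, together with the monomials
$$t^{-1}Z_{a_1}\cdots Z_{a_b},\qquad a_i\in B_i .$$
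Setting $t=e^{-R}$, we obtain data as in \ref{poly} and \ref{toric}. Let
$\mathcal T\subset\cp^A$ be the closure of the image of $\T\times\C^*$ under
these monomials, with $t$ as the last coordinate. The monomials are
holomorphic sections of $L^b$, so they also define a map $W:\VV\to\mathcal T$.

Near a point of $\VV_0$ choose $a_i\in B_i$ with $s_{a_i}\neq0$, for
$0\le i\le b$. Put
$$\xi_i=\frac{Z_{a_i}}{Z_{a_0}}\ \ (i\ge1),\qquad
\zeta_a=\frac{Z_a}{Z_{a_i}}\ \ (a\in B_i\smallsetminus\{a_i\}),\qquad
\varepsilon=\frac{\xi_1\cdots\xi_b}{t}.$$
These form a basis of the characters of $\T\times\C^*$. Every element of $A$
divided by $Z_{a_0}^b$ is a polynomial in them. Conversely, these quotients
include $\varepsilon$, each $\xi_i$, and either $\zeta_a$ or
$\varepsilon\zeta_a$ for each $a$. So the open subset of $\mathcal T$ where
$Z_{a_0}^b\ne0$ and $\varepsilon\ne0$ is $\C^r\times\C^*$, with coordinates
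$(\xi,\zeta,\varepsilon)$. In it $O$ is given by $\prod\xi_i=0$, and the
$\T$-orbits in $O$ are the coordinate strata.

On $\VV$, the functions $\xi_i$ and $\zeta_a$ are local equations of $E_i$ and
$H_a$, and $\varepsilon$ is a unit. The functions $t$ and $\zeta_a$,
$a\in B_0$, show that $W$ is an embedding near $\VV_0$. The normal crossing
condition says that $W(\VV)$ is transverse in $\mathcal T$ to the orbits in
$O$.

Let $\ZZ$ be the preimage of $W(\VV)$ under a tubular retraction onto the
smooth locus of $\mathcal T$, restricted to a small neighborhood of the compact
set $W(\VV_0)=W(\VV)\cap O$. The frontier of $\ZZ$ is compact and disjoint
from $O$. So $\ZZ$ satisfies Definition \ref{tf}, with $V_R=\VV_{e^{-R}}$.

The cells of $\Pi$ correspond to the pairs $(I,J)$, $I\neq\emptyset$, for which
$\bigcap_IE_i\cap\bigcap_JH_a$ is non-empty. The coordinates above show that
$W_F$ is an embedding for such a cell $F$, so $Y_F$ is the corresponding open
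stratum. Along $z=e^{Ry}$ with $y\in F$, the functions $\xi_i$, $i\in I$, and
$\zeta_a$, $a\in J$, are positive powers of $t$, and the other coordinates are
constant. The exponents identify $F$ with the product of the open simplex on
$I$ and $(0,\infty)^J$. Its closure in $\bar\Pi$ is
$\Delta^{|I|-1}\times[0,\infty]^J$.

Apply Theorem \ref{gen}, and replace $\bar\Pi$ by the space of connected
components of the fibers. The components of $K_F$ correspond to those of $Q_F$,
and hence to those of $Y_F$. So the new base has a copy of $F$ for each
component of $Y_F$. By Proposition \ref{local}, the copies are attached by the
maps $\pi_0(Q_G)\to\pi_0(Q_F)$ given by \eqref{prod}.

We check that these maps are the incidence relations of the strata. For
$\xi\in\sigma_G$ the maps $z\mapsto\kappa^sW_F(ze^{u\xi})$ converge to
$\kappa^sW_G\pi$ as $u\to\infty$, locally in $C^1$ and uniformly in $s$. By the
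implicit function theorem we obtain maps
$$\pi_0\big((\kappa^sW_G)^{-1}\ZZ\big)\to\pi_0\big((\kappa^sW_F)^{-1}\ZZ\big)$$
that are locally constant in $s$. For $s=1$ they are the attaching maps. For
$s=0$ they send a component of a stratum to the component in whose closure it
lies. Hence the new base is $B(\VV,H)$.

Finally, the fibers $\VV_t$ with small $t\ne0$ are all symplectomorphic by
Moser's theorem. This proves Theorem \ref{degen}.

\end{document}
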